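\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumitem}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Zbar}{\overline{\mathbb Z}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\OO}{\mathcal O}
\newcommand{\calB}{\mathcal B}
\newcommand{\calE}{\mathcal E}
\newcommand{\calR}{\mathcal R}
\newcommand{\p}{\mathfrak p}
\newcommand{\w}{\mathfrak w}
\newcommand{\conn}{\mathrm{conn}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\git}{/\!\!/}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
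\DeclareMathOperator{\ST}{ST}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newenvironment{romanenum}{\begin{enumerate}[label=(\roman*)]}{\end{enumerate}}
\newenvironment{alphenum}{\begin{enumerate}[label=(\alph*)]}{\end{enumerate}}

\begin{document}
\title[Determining monodromy groups and Sato--Tate laws]{Determining monodromy groups and Sato--Tate laws of compatible systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to a Frobenius polynomial a finite set of algebraic numbers, which records the congruences among its roots at the primes that ramify in its splitting field. For a random Frobenius polynomial of a compatible system, this set gives the root datum of the connected monodromy group. It also gives the Weyl density on the component that contains the Frobenius element, so one polynomial determines the Sato--Tate law of its whole component. There is no restriction on the connected group or on its representation. Over global function fields the results are unconditional and apply to every component. For the cohomology of a smooth projective variety over a number field they depend on the Tate conjecture, and apply to the components that act trivially on the fundamental group of the connected monodromy group.
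\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a global field, with separable closure $\Kbar$ and Galois group $\Gal_K$. Let $\Qbar$ be the field of algebraic numbers in $\CC$. Fix a prime $\ell_0\neq\operatorname{char}K$ and an embedding $\Qbar\hookrightarrow\Qbar_{\ell_0}$. We consider continuous representations
\[
\rho\colon \Gal_K\to\GL_n(\Qbar_{\ell_0})
\]
of the following two kinds.
\begin{itemize}
\item[(F)] $K$ has characteristic $p>0$. The representation $\rho$ is semisimple and unramified at all but finitely many primes, and its Frobenius eigenvalues are algebraic numbers that are units away from $p$.
\item[(N)] $K$ is a number field, and $\rho$ is $H^i(X_{\Kbar},\Qbar_{\ell_0})(j)$ or $H^i(X_{\Kbar},\Qbar_{\ell_0})\oplus\Qbar_{\ell_0}(-1)$. Here $X/K$ is a smooth, projective and geometrically irreducible variety whose powers satisfy the Tate conjecture (Conjecture~\ref{C:Tate}).
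\end{itemize}
Case (F) includes the semisimplified cohomology of every smooth projective variety over $K$. By \cite{Laf}, it also includes every irreducible lisse sheaf on a curve whose determinant has finite order.

The \defi{monodromy group} $G_\rho$ is the Zariski closure of the image of $\rho$. Its identity component $G_\rho^\circ$ is reductive, and we regard $G_\rho$ and its representation as defined over $\Qbar$. Let $K^\conn$ be the extension of $K$ cut out by $G_\rho/G_\rho^\circ$. For all but finitely many primes $\p$ of $K$ we have a \defi{Frobenius polynomial} $P_\p(x)\in\Qbar[x]$. We call its roots \defi{eigenvalues}, to distinguish them from the roots of a reductive group.

Zywina \cite{Zyw} showed that, for an abelian variety over a number field, two random Frobenius polynomials determine the root datum of $G_\rho^\circ$. He assumes the Mumford--Tate conjecture and a compatibility of Frobenius classes, for which see \cite{KZ}. The eigenvalues generate the character group, and their Galois group gives the Weyl group. To find the roots he uses that the representation is minuscule. For other representations the character group, the Weyl group and the weights do not determine the roots, cf.~\S\ref{SS:example1}. His method also gives no information about the other components of $G_\rho$.

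We show that the missing information is carried by the primes that ramify in the splitting field of $P_\p$. Let $\Phi_\p\subseteq\Qbar^\times$ be the group generated by the eigenvalues. Set $\Phi_\p^+:=\mu_\infty\Phi_\p$, where $\mu_\infty$ is the group of roots of unity. An element of $\Phi_\p^+$ is \defi{primitive} if its image in the lattice $\Phi_\p^+/\mu_\infty$ is part of a basis. An embedding $\lambda\colon\Qbar\hookrightarrow\Qbar_\ell$ determines a prime of $\Qbar$ and an inertia group $I_\lambda\subseteq\Gal_\QQ$.

\begin{defn}\label{D:type}
Let $\chi\in\Phi_\p^+$ be primitive. We say that $\lambda$ has \defi{type} $\chi$ if
\begin{itemize}
\item $\chi\equiv 1\pmod\lambda$, and
\item the numbers $\tau(b)/b$, with $\tau\in I_\lambda$ and $b$ an eigenvalue, are integer powers of $\chi$ and are not all equal to $1$.
\end{itemize}
For a real number $y$, let $\calR_{\p,y}$ be the set of types of the embeddings $\lambda\colon\Qbar\hookrightarrow\Qbar_\ell$ with $\ell>y$ and $\p\nmid\ell$.
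\end{defn}

The set $\calR_{\p,y}$ is finite and closed under inversion. It depends only on $P_\p$, on $y$, and on the residue characteristic of $\p$. In what follows, ``almost all'' means outside a set of primes of natural density $0$.

\begin{thm}\label{T:main}
Let $\rho$ be as in \textup{(F)} or \textup{(N)}. There is a number $y_0$ such that, for each $y\geq y_0$, the following hold for almost all primes $\p$ that split completely in $K^\conn$.
\begin{romanenum}
\item There is an isomorphism from the character group of a maximal torus of $G_\rho^\circ$ to $\Phi_\p$ that takes the weights of $\rho$ to the eigenvalues, with multiplicities.
\item It takes the set of roots of $G_\rho^\circ$ to
\[
\{\chi:\ \chi\in\calR_{\p,y},\ -\chi\notin\calR_{\p,y}\}\ \cup\ \{\chi^2:\ \chi\in\calR_{\p,y},\ -\chi\in\calR_{\p,y}\}.
\]
\item Suppose that $\lambda$ has type $\chi$, with $\ell>y$ and $\p\nmid\ell$, and let $\alpha$ be the root corresponding to $\chi$. If $\tau\in I_\lambda$ moves an eigenvalue, then the coroot $\alpha^\vee$ is given by $\tau(b)=b\,\alpha^{-\langle b,\alpha^\vee\rangle}$ for $b\in\Phi_\p$.
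\end{romanenum}
In particular, $P_\p$ determines $G_\rho^\circ$ and its representation up to isomorphism over $\Qbar$.
\end{thm}

\subsection{Sato--Tate laws}

Let $C$ be a component of $G_\rho$, and let $U$ be a maximal compact subgroup of $G_\rho(\CC)$. The \defi{law} of $C$ is the distribution $\nu_C$ of the characteristic polynomial of a Haar-random element of $U\cap C$.

Let $\mathbb T_\p$ be the set of homomorphisms $u\colon\Phi_\p^+\to U(1)$ that are the identity on $\mu_\infty$. It is a principal homogeneous space under a compact torus, so it has an invariant measure $du$. Consider the probability measure on $\mathbb T_\p$ proportional to
\begin{equation}\label{E:density}
\prod_{\chi\in\calR_{\p,y}}|1-u(\chi)|\ du .
\end{equation}
Let $\nu_{\p,y}$ be its image under $u\mapsto\prod_b(x-u(b))$, where $b$ runs over the eigenvalues with multiplicity.

The \defi{fundamental group} $\pi_1(G_\rho^\circ)$ is the quotient of the cocharacter lattice by the coroot lattice. The components of $G_\rho$ act on it by conjugation.

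\begin{thm}\label{T:ST}
Let $\rho$ be as in \textup{(F)} or \textup{(N)}, and let $C$ be a component of $G_\rho$. In case \textup{(N)}, assume that $C$ acts trivially on $\pi_1(G_\rho^\circ)$. There is a number $y_0$ such that, for each $y\geq y_0$, we have
\[
\nu_{\p,y}=\nu_C
\]
for almost all primes $\p$ that have a Frobenius element in $C$.
\end{thm}

Suppose that we are in case (F) and that the irreducible constituents of $\rho$ have determinants of finite order. By Deligne's equidistribution theorem \cite[\S3.5]{Del}, $\nu_C$ is the limiting distribution of the $P_\p$ with Frobenius in $C$. So one random Frobenius polynomial determines the distribution of all the others in its component.

In case (N), take $\rho=H^i\oplus\Qbar_{\ell_0}(-1)$. The Sato--Tate group $\ST$ is the kernel of the action of $U$ on the second summand, and $U$ is the product of $\ST$ with the central circle given by the weight. The theorem therefore gives the distribution of characteristic polynomials on $\ST\cap C$ as well.

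The parameter $y$ can be chosen without any knowledge of $\rho$.

\begin{cor}\label{C:universal}
There is a function $y(N)$, the same for all $K$ and $\rho$, such that Theorems~\ref{T:main} and \ref{T:ST} hold with $y=y(N(\p))$.
\end{cor}

\begin{remark}
\begin{romanenum}
\item We prove no new case of the Tate or Mumford--Tate conjectures, and case (N) is conditional. The Tate conjecture is used only to verify Definition~\ref{D:strong}. For an abelian variety over $K^\conn$, that definition already follows from the hypotheses of \cite{Zyw}.
\item The condition on $C$ holds for the identity component. It holds for every component if $G_\rho^\circ$ has simply connected derived group and its connected center is central in $G_\rho$. We have not been able to remove it in case (N).
\item We give no explicit value for $y_0$ or $y(N)$, and no rate of decay for the exceptional primes.
\end{romanenum}
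\end{remark}

\subsection{Dimension of algebraic classes}

The number of eigenvalues on $H^2(1)$ that are roots of unity is an upper bound for the geometric Picard number. This bound is the basis of van Luijk's method \cite{vL}. It counts the whole zero weight space, and Charles \cite{Cha} showed that for some K3 surfaces it is too large at every prime. The density (\ref{E:density}) removes the excess.

\begin{cor}\label{C:cycles}
Let $X$ be as in \textup{(N)} and let $\rho=H^{2j}(X_{\Kbar},\Qbar_{\ell_0})(j)$. For $y\geq y_0$ and almost all $\p$ that split completely in $K^\conn$, the rank of the group of codimension $j$ cycle classes on $X_{\Kbar}$ is the mean value of $\sum_b u(b)$ with respect to \textup{(\ref{E:density})}. In particular, one random Frobenius polynomial determines the geometric Picard number of $X$.
\end{cor}
\begin{proof}
By the Tate conjecture, the rank is the dimension of the $G_\rho^\circ$-invariants. This is the mean of the trace over $U\cap G_\rho^\circ$, so Theorem~\ref{T:ST} applies.
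\end{proof}

\subsection{Monodromy of complex families}

Case (F) has an unconditional consequence in characteristic $0$. Let $\mathcal X\to B$ be a smooth projective family over a smooth, geometrically connected curve over a subfield of $\CC$ that is finite over $\QQ$. Let $M$ be the Zariski closure of the image of $\pi_1(B(\CC))$ acting on $H^i$ of a fiber.

\begin{cor}
For all but finitely many primes $v$, the group $M^\circ_{\Qbar}$ and its representation are determined by the Frobenius polynomial on $H^i$ of one fiber of the reduction of $\mathcal X\to B$ modulo $v$. One may use the fiber at almost any closed point with Frobenius in the identity component.
\end{cor}
\begin{proof}
Let $\rho$ be the semisimplified representation on $H^i$ of the reduced family. For all but finitely many $v$, its geometric monodromy group is $M$ \cite[8.18.2]{Kat}, \cite[3.4.1]{Del}. The group $M^\circ$ is semisimple \cite[1.3.9]{Del} and $G_\rho/M$ is commutative. So $M^\circ$ is the derived group of $G_\rho^\circ$, and Theorem~\ref{T:main} applies.
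\end{proof}

\subsection{An example}\label{SS:example1}

Let $\sigma$ be a two-dimensional representation as in (F) with monodromy group $\SL_2$. The representations $\sigma\oplus 1$ and $\operatorname{Sym}^2\sigma$ have monodromy groups $\SL_2$ and $\PGL_2$. For both of them we have
\[
P_\p(x)=(x-1)(x^2-ax+1),
\]
with eigenvalues $b,1,b^{-1}$, and the Weyl group interchanges $b$ and $b^{-1}$. The character groups, the weights and the Weyl groups are thus the same.

For $\sigma\oplus1$, large primes dividing $a-2$ or $a+2$ to odd order ramify, and they have types $b$ and $-b$, respectively. Theorem~\ref{T:main} gives the roots $b^{\pm2}$. For $\operatorname{Sym}^2\sigma$, the number $a+2$ is a square in a fixed number field. The type $-b$ does not occur, and we get the roots $b^{\pm1}$.

\subsection{A disconnected example}

Take a non-CM elliptic curve over a quadratic field that is not geometrically isogenous to its conjugate. Let $\rho$ be $H^1$ of its Weil restriction to $\QQ$. At an inert prime $p$ we have $P_p(x)=x^4-ax^2+p^2$, with eigenvalues $\pm b$ and $\pm p/b$.

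A large prime dividing $a\mp2p$ to odd order has type $\pm b^2/p$, and its inertia group takes $b$ to $\pm p/b$. With $z=u(b^2/p)$, the density (\ref{E:density}) is $|1-z^2|^2$. This is the semicircle law for $z+z^{-1}$, the variable corresponding to $a/p$.

\subsection{Overview of the proof}

The semisimple conjugacy classes in a component are parametrized by a coset $Z$ of a torus, modulo a finite group $W$. The Weyl density vanishes to order two along finitely many hypersurfaces in $Z$, which we call walls, and the walls determine it. A Frobenius class gives a point $t\in Z(\Qbar)$. We show that the types of large primes are exactly the values at $t$ of the equations of the walls.

Both inclusions are proved on the simply connected cover of the derived group. There, Steinberg's connectedness theorem shows that every hypersurface fixed by a reflection is a wall, which excludes false types. Unique factorization shows that each orbit of walls gives an irreducible and reduced divisor in the component. A Frobenius element then meets this divisor transversally modulo $\ell$ with probability $\gg1/\ell$, and the sum of these probabilities diverges.

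Frobenius tori are due to Serre \cite{Ser}. Larsen and Pink \cite{LP} used their splitting fields to study Weyl groups in compatible systems. Sieving for maximal Galois groups appears in \cite{Chav,JKZ,Zyw}, and for cosets of linear groups in \cite{LR}. Our use of inertia extends the classical fact that a prime dividing a discriminant exactly once gives a transposition. The main external inputs are Larsen's maximality theorem \cite{Lar} and, in case (F), Drinfeld's theorem on independence of $\ell$ \cite{Dri}, which builds on \cite{Laf,Chin}.

\subsection{Structure of paper}

In \S\ref{S:groups}, we describe conjugacy classes and walls in a component of a reductive group. In \S\ref{S:systems}, we state the properties of compatible systems that we need and verify them in cases (F) and (N). The sieve is carried out in \S\ref{S:sieve}. The theorems are proved in \S\ref{S:finding}.

\subsection{Notation}

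Frobenius elements at primes of $K$ are geometric. The letter $\ell$ denotes a prime different from $\operatorname{char}K$. We write $\Zbar_\ell$ for the integers of $\Qbar_\ell$, and $\ZZ_\ell^\nr$ for those of the maximal unramified extension of $\QQ_\ell$. The valuation $v$ on $\Qbar_\ell$ satisfies $v(\ell)=1$. For an algebraic group $G$, the derived group of $G^\circ$ is $G^\der$. The affine quotient of $G$ by the conjugation action of $G^\circ$ is $G\git G^\circ$, and the \defi{class} of an element is its image there.

\section{Reductive groups}\label{S:groups}

Let $G$ be a linear algebraic group over $\Qbar$ with $G^\circ$ reductive, and let $C$ be a component of $G$. For background on conjugacy in $C$, see \cite{Ste,Moh}.

\subsection{Walls}

Choose a maximal torus $T$ and a Borel subgroup $B\supseteq T$ of $G^\circ$. Choose $s\in C$ normalizing both. Let $\theta$ be conjugation by $s$, and set
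\[
S:=(T^\theta)^\circ,\qquad Z:=sS.
\]
A power of $s$ lies in $S$. After multiplying $s$ by an element of $S$, we may assume that it has finite order. The sum of the positive coroots is fixed by $\theta$, so no root is trivial on $S$ and the centralizer of $S$ in $G^\circ$ is $T$. It follows that $S$ is a maximal torus in the centralizer of each $z\in Z$. The normalizer of $Z$ in $G^\circ$ has identity component $S$, so it acts on $Z$ through a finite group of automorphisms $W$.

Let $X^+(Z)$ be the group of functions $su\mapsto\zeta\chi(u)$ on $Z$, where $\zeta\in\mu_\infty$ and $\chi$ is a character of $S$. Primitive elements of $X^+(Z)$ are defined as for $\Phi_\p^+$. If $\chi$ is primitive, then $\{\chi=1\}$ is an irreducible hypersurface, and the elements of $X^+(Z)$ that equal $1$ on it are the powers of $\chi$. Define
\[
D(z):=\det\big(1-\Ad(z)\mid \Lie G/\Lie S\big),\qquad z\in Z.
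\]
A \defi{wall} is an irreducible component of $\{D=0\}$. Let $\calR(Z)$ be the set of primitive $\chi\in X^+(Z)$ for which $\{\chi=1\}$ is a wall.

\begin{lemma}\label{L:walls}
\begin{romanenum}
\item The map $Z/W\to C\git G^\circ$ is an isomorphism.
\item Every wall has the form $\{\chi=1\}$ with $\chi$ primitive, and $D$ vanishes along it to order exactly $2$.
\item Let $U$ be a maximal compact subgroup of $G(\CC)$, and let $S_c$ be that of $S(\CC)$. The class of a Haar-random element of $U\cap C$ is distributed like the class of $z\in sS_c$, under the probability measure proportional to $\prod_{\chi\in\calR(Z)}|1-\chi(z)|\,dz$.
\end{romanenum}
\end{lemma}
\begin{proof}
The points of $C\git G^\circ$ are the conjugacy classes of semisimple elements. Such an element normalizes a Borel subgroup and a maximal torus in it \cite[7.5]{Ste}, so it is conjugate into $sT$. It is then conjugate into $Z$ because $T=S\cdot(1-\theta)T$. If two elements of $Z$ are conjugate, then the conjugating element can be chosen to normalize $S$, by the conjugacy of maximal tori in their centralizers. It then normalizes $Z$. So the map in (i) is bijective. It is an isomorphism since its target is normal and we are in characteristic $0$.

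The group generated by $Z$ is diagonalizable. Its eigenvalues on $\Lie T/\Lie S$ are constants on $Z$ different from $1$. Its eigenvalues on $\Lie G/\Lie T$ are nonconstant elements $\beta\in X^+(Z)$. Thus $D$ is a nonzero constant times $\prod_\beta(1-\beta)$. Each $1-\beta$ is a product of factors $1-\chi$, with $\chi$ primitive, that define distinct hypersurfaces. The $\beta$ with $\beta(z)=1$ give the roots of the connected centralizer of $z$, which is reductive. If $z$ lies on exactly one wall, these roots are proportional, so there are two of them. This proves (ii).

By (ii), the product in (iii) is proportional to $|D(z)|$ on $sS_c$. So (iii) is Weyl's integration formula for a component of a compact group, cf.~\cite{Wen}.
\end{proof}

\subsection{The simply connected cover}\label{SS:cover}

For the rest of this section we assume that
\begin{equation}\label{E:star}
\text{$C$ acts trivially on $\pi_1(G^\circ)$.}
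\end{equation}
Let $A$ be the connected center of $G^\circ$. By (\ref{E:star}), it commutes with $C$. Let $G'$ be the simply connected cover of $G^\der$. The automorphism $\theta$ lifts to $G'$, and we have a homomorphism $\pi\colon G'\rtimes\langle s\rangle\to G$.

Set $C':=sG'$. Let $T'$ be the inverse image of $T$ in $G'$, and define $S'$, $Z'$ and $W'$ as above. Let $q\colon C'\to Z'/W'$ be the quotient map. The maps
\[
A\times C'\to C,\qquad A\times Z'\to Z,\qquad (a,g)\mapsto a\,\pi(g),
\]
are finite, \'etale and surjective. The function $D$ on $Z$ pulls back to the corresponding function on $Z'$, which we also denote by $D$.

\begin{lemma}\label{L:cover}
\begin{romanenum}
\item There is a surjective homomorphism $W'\to W$ for which $A\times Z'\to Z$ is equivariant, with $W'$ acting trivially on $A$.
\item The group $W'$ acts freely on the complement of the walls of $Z'$. Each wall $Y'$ is fixed pointwise by a unique $w_{Y'}\in W'-\{1\}$. A point of $Y'$ that lies on no other wall has stabilizer $\{1,w_{Y'}\}$.
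\item For each $W'$-orbit $\w$ of walls, there is a function $D_\w$ on $Z'/W'$ whose divisor on $Z'$ is $2\sum_{Y'\in\w}Y'$. The hypersurface $D_\w\circ q=0$ in $C'$ is reduced and irreducible.
\item The open set $D\neq0$ of $C'\times_{Z'/W'}Z'$ is irreducible.
\end{romanenum}
\end{lemma}
\begin{proof}
(i) The automorphism $\theta$ permutes a basis of the coroot lattice $X_*(T')$, so we have $H^1(\langle\theta\rangle,X_*(T'))=0$. By (\ref{E:star}), the map $X_*(S)=X_*(T)^\theta\to\pi_1(G^\circ)$ is then surjective. Hence the isogeny $T'/S'\to T/S$ is surjective on cocharacters, and so is an isomorphism. The inverse image of $S$ in $G'$ is therefore $S'$. It follows that $n\in G'$ normalizes $Z'$ if and only if $\pi(n)$ normalizes $Z$. This proves (i) since $G^\circ=A\,\pi(G')$.

(ii) The centralizer in $G'$ of $z\in Z'$ is connected \cite[8.1]{Ste}. The stabilizer of $z$ in $W'$ is thus the Weyl group of this centralizer with respect to $S'$. The centralizer has no roots if $D(z)\neq0$, and it has two roots if $z$ lies on exactly one wall. In the second case, its reflection fixes that wall pointwise.

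(iii) The ring $\OO(C')\cong\OO(G')$ is a unique factorization domain whose units are constant. The group $G'$ is connected and has no nontrivial characters, so every prime factor of an invariant function is invariant. Hence $\OO(Z'/W')=\OO(C')^{G'}$ is a unique factorization domain, and its primes remain prime in $\OO(C')$. Let $D_\w$ be the prime that defines the image of the walls in $\w$. By (ii), $Z'\to Z'/W'$ has ramification index $2$ along them.

(iv) If $g\in C'$ and $D(q(g))\neq0$, then the centralizer of the semisimple part of $g$ is a torus, so $g$ is semisimple. The open set in question is thus the image of $G'\times\{z\in Z':D(z)\neq0\}$ under $(h,z)\mapsto(hzh^{-1},z)$.
\end{proof}

\subsection{Weights}\label{SS:weights}

Let $V$ be a representation of $G$ on which $\Lie G^\der$ acts faithfully. Let $Z_V$ be the image of $Z$ in $\GL(V)$. It plays the role of $Z$ for the image of $C$, and $W$ acts on it.

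Up to translation, $A\times Z'\to Z_V$ is a surjective homomorphism of tori whose restriction to $Z'$ has finite kernel. It respects the functions $D$. So the walls of $Z_V$ are precisely the images of the sets $A\times Y'$, with $Y'$ a wall of $Z'$.

The eigenvalues of $z\in Z_V$ on $V$ are given by elements of $X^+(Z_V)$, which we call the \defi{weights}. Together with $\mu_\infty$, they generate $X^+(Z_V)$.

\section{Compatible systems}\label{S:systems}

\subsection{Strong compatibility}

Let $G$ be as in \S\ref{S:groups}. Suppose that for each $\ell$ and each embedding $\lambda\colon\Qbar\hookrightarrow\Qbar_\ell$ we have a continuous homomorphism $\rho_\lambda\colon\Gal_K\to G(\Qbar_\ell)$.

\begin{defn}\label{D:strong}
The system $\{\rho_\lambda\}$ is \defi{strongly compatible} if there are a finite set $\Sigma$ of places of $K$, and a number field $E$ over which $G$ is defined, such that the following hold.
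\begin{alphenum}
\item Each $\rho_\lambda$ has Zariski dense image, and the induced map $\Gal_K\to G/G^\circ$ does not depend on $\lambda$.
\item For each Frobenius element $\varphi\in\Gal_K$ at a prime $\p\notin\Sigma$, there is a point $F_\varphi\in(G\git G^\circ)(E)$ with the following property. If $\p\nmid\ell$, then $\rho_\lambda$ is unramified at $\p$ and $\rho_\lambda(\varphi)$ has class $\lambda(F_\varphi)$.
\item Either $G^\circ$ is the product of a torus and a simply connected semisimple group, or $K$ is a number field and $\rho_\lambda(\Gal_K)\subseteq G(\ZZ_\ell^\nr)$ for all large $\ell$. The second condition refers to a model of $G$ over some ring $\OO_E[1/N]$.
\end{alphenum}
\end{defn}

Let $K_0$ be the extension of $K$ cut out by $G/G^\circ$. For a component $C$, let $G_C$ be the subgroup of $G$ generated by $C$, and let $K_C\subseteq K_0$ be the corresponding field. The $G^\circ$-classes and the $G_C$-classes in $C$ coincide. So the coordinate ring of $C\git G^\circ$ is spanned by restrictions of characters of representations of $G_C$.

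\subsection{The two cases}

We use the Tate conjecture in the following form.

\begin{conj}[Tate]\label{C:Tate}
For every finite extension $L/K$, every $m\geq1$ and every $\ell$, the action of $\Gal_L$ on $H^*(X^m_{\Kbar},\QQ_\ell)$ is semisimple. For every $k$, the $\Gal_L$-invariants of $H^{2k}(X^m_{\Kbar},\QQ_\ell)(k)$ are spanned by the classes of algebraic cycles on $X^m_L$.
\end{conj}

\begin{prop}\label{P:cases}
Let $\rho$ be as in \textup{(F)} or \textup{(N)}. There are a strongly compatible system $\{\rho_\lambda\}$ and a representation $V$ of its group $G$, faithful on $\Lie G^\der$, such that $\rho$ is the composition of one of the $\rho_\lambda$ with $V$.

In case \textup{(F)}, every component of $G$ satisfies \textup{(\ref{E:star})}. In case \textup{(N)}, we may take $G=G_\rho$ and $E=\QQ$.
\end{prop}
\begin{proof}
First consider case (F). Write $\rho=\bigoplus_{j=1}^k\rho_j\otimes c_j^{\deg}$, where $\rho_j$ is irreducible with determinant of finite order \cite[1.3.4]{Del}. The $c_j$ are algebraic and are units away from $p$. Let $\Pi$ be the fundamental group of a curve with function field $K$ on which $\rho$ is unramified. Then $\bigoplus\rho_j$ factors through the pro-semisimple completion $\widehat\Pi$.

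Drinfeld proves that $\widehat\Pi$, as a group over $\Qbar$, is independent of $\lambda$, together with its map to $\Pi$ and the classes of Frobenius elements in $(\widehat\Pi\git\widehat\Pi^\circ)(\Qbar)$ \cite[Theorem~1.4.1]{Dri}. He also proves that $\widehat\Pi^\circ$ is a product of simply connected almost simple groups \cite[\S3]{Dri}. Divide $\widehat\Pi$ by the factors that act trivially on $\bigoplus\rho_j$. The result has a quotient $G_1$ of finite type, with the same identity component, through which $\bigoplus\rho_j$ factors. We obtain homomorphisms $\rho_{1,\lambda}\colon\Pi\to G_1(\Qbar_\ell)$ with dense images and compatible Frobenius classes.

These classes are defined over one number field. Indeed, the coordinate ring of each $C\git G_1^\circ$ is generated by finitely many characters of irreducible representations of $G_{1,C}$. Each gives an irreducible representation of $\Gal_{K_C}$ with determinant of finite order, whose Frobenius traces lie in a number field \cite[VII.6]{Laf}.

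Set $\rho_\lambda:=(\rho_{1,\lambda},\lambda(c_1)^{\deg},\ldots,\lambda(c_k)^{\deg})$, and let $G\subseteq G_1\times\GG_m^k$ be the Zariski closure of its image. Taking commutators shows that $G$ contains $G_1^\circ$. So $G$ is determined by its image in $(G_1/G_1^\circ)\times\GG_m^k$, and does not depend on $\lambda$. The group $G^\circ$ is the product of $G_1^\circ$ and a torus that is central in $G$. All the assertions in case (F) follow.

Now consider case (N). Fix an embedding $\Kbar\subseteq\CC$ and set $H:=H^i(X(\CC),\QQ)$. By Poincar\'e duality and hard Lefschetz, every tensor space formed from $H$ and $\QQ(1)$ is isomorphic to some $H^{\otimes m}(k)$, compatibly with the Galois actions. By Conjecture~\ref{C:Tate}, the $\Gal_L$-invariants of $H^{\otimes m}(k)\otimes\QQ_\ell$ are spanned by a rational subspace of algebraic classes that is independent of $\ell$.

Let $V$ be the Betti realization corresponding to $\rho$. A reductive group is determined by its tensor invariants, so the monodromy groups of the $V\otimes\QQ_\ell$ are the base changes of one group $G\subseteq\GL(V)$ over $\QQ$. The group $\Gal_K$ acts on the $G^\circ$-invariants through its action on cycles. This gives (a). Condition (c) holds because $\Gal_K$ preserves integral cohomology.

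The characters of $G_C$ are spanned by the functions $g\mapsto\tr(eg\mid H^{\otimes m}(k))$, where $e$ is a rational endomorphism commuting with $\Gal_{K_C}$. Extend $e$ by zero on the other K\"unneth summands of $H^*(X^m)$. By Conjecture~\ref{C:Tate}, it is the class of a correspondence over $K_C$ with rational coefficients. At a prime of good reduction, the Lefschetz formula expresses $\tr(e\varphi)$ as an intersection number on the special fiber, times a sign and a power of $N(\p)$. It is therefore rational and independent of $\ell$. This gives (b).
\end{proof}

\subsection{Large images}

Fix a strongly compatible system. Enlarge $E$ so that $G^\circ$ is split, and let $A$ and $G'$ be the connected center and the simply connected group of \S\ref{SS:cover}. Let $\Delta$ be the closure of the commutator subgroup of $\Gal_{K_0}$.

For each $\ell$ that splits completely in $E$, fix one embedding $\lambda$ and set $\Gamma_\ell:=\rho_\lambda(\Gal_{K_0})$. By continuity and Definition~\ref{D:strong}(b), every element of $\rho_\lambda(\Gal_K)$ has a $\QQ_\ell$-rational class.

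We use the following theorem of Larsen \cite[Theorem~3.17]{Lar}; see also \cite[\S6]{BHKT} for function fields. Consider a compatible system of semisimple $\QQ_\ell$-representations with rational Frobenius polynomials. Intersect the Galois image with the connected monodromy group, project to the adjoint group, and take the inverse image in the $\QQ_\ell$-points of the simply connected cover. Then for $\ell$ in a set of Dirichlet density $1$, the result is a hyperspecial maximal compact subgroup.

\begin{prop}\label{P:large}
There is a set $\Lambda$, consisting of the primes that split completely in $E$ apart from a set of Dirichlet density $0$, with the following properties. For $\ell\in\Lambda$, the homomorphism $\rho_\lambda$ takes values in the $\QQ_\ell$-points of a $\QQ_\ell$-form $G_\ell$ of $G$, and:
\begin{romanenum}
\item The connected center of $G_\ell^\circ$ is the split torus $A_{\QQ_\ell}$.
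\item The simply connected cover of $G_\ell^\der$ has a semisimple model $H_\ell$ over $\ZZ_\ell$ that is preserved by conjugation by $\rho_\lambda(\Gal_K)$. The group $H_\ell(\ZZ_\ell)$ is the inverse image in $H_\ell(\QQ_\ell)$ of the adjoint image of $\Gamma_\ell$.
\item For every finite set $L\subseteq\Lambda$, the image of $\Delta$ in $\prod_{\ell\in L}\Gamma_\ell$ is $\prod_{\ell\in L}\pi(H_\ell(\ZZ_\ell))$.
\end{romanenum}
\end{prop}
\begin{proof}
Choose a faithful representation $r$ of $G$ over $E$, of dimension $d$. For any $\ell$, form the sum of $d!$ copies of $r\circ\rho_\lambda$ for one $\lambda$ above each embedding $E\hookrightarrow\Qbar_\ell$. This representation is semisimple and has traces in $\QQ_\ell$. It is realizable over $\QQ_\ell$, because the Schur index of each constituent divides $d!$. We obtain a system to which Larsen's theorem applies.

If $\ell$ splits completely in $E$, then each summand $(r\circ\rho_\lambda)^{\oplus d!}$ is realizable over $\QQ_\ell$. Let $G_\ell$ be the monodromy group of the summand for our chosen $\lambda$. Its simply connected group is a direct factor of the one in Larsen's theorem. So the inverse image in (ii) is compact and contains a hyperspecial subgroup $H_\ell(\ZZ_\ell)$, and hence equals it. The group $\rho_\lambda(\Gal_K)$ normalizes $H_\ell(\ZZ_\ell)$. It therefore fixes the corresponding vertex of the building and preserves the model. This proves (ii).

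The characters of $G^\circ$ take values in $\QQ_\ell$ on the Zariski dense group $\Gamma_\ell$, so they are defined over $\QQ_\ell$ on $G_\ell^\circ$. Their restrictions to $A$ have finite index in its character group. This proves (i).

Remove the primes $\ell\leq7$ from $\Lambda$. Then $H_\ell(\ZZ_\ell)$ is topologically perfect. Commutators in $G^\circ_\ell$ depend only on adjoint images and lift canonically to $H_\ell$. So (ii) gives $\rho_\lambda(\Delta)=\pi(H_\ell(\ZZ_\ell))$. The finite simple quotients of this group are of Lie type in characteristic $\ell$, so none occurs for two different primes. Goursat's lemma gives (iii).
\end{proof}

\subsection{Characters}

\begin{lemma}\label{L:characters}
Let $C$ be a component of $G$. The following holds for almost all $\p$. If $\varphi$ is a Frobenius element at $\p$ that maps into $C$, and $\psi\colon G_C\to\GG_m$ is nontrivial on $G^\circ$, then $\psi(F_\varphi)$ is not a root of unity.
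\end{lemma}
\begin{proof}
The element $\varphi$ is a Frobenius element at a prime $\p'$ of $K_C$ with $N(\p')=N(\p)$. The characters $\psi\circ\rho_\lambda$ of $\Gal_{K_C}$ have infinite order, and their Frobenius values lie in a number field.

If $K$ is a function field, then a power of $\psi\circ\rho_\lambda$ has the form $c^{\deg}$ with $c$ not a root of unity, and the claim follows.

If $K$ is a number field, then $\psi\circ\rho_\lambda$ comes from an algebraic Hecke character \cite{Hen}. Its infinity type $(n_\sigma)$, indexed by the embeddings $\sigma\colon K_C\hookrightarrow\Qbar$, is nonzero. The number $\psi(F_\varphi)$ generates the fractional ideal $\prod_\sigma\sigma(\p')^{n_\sigma}$. For almost all $\p$, the norm $N(\p)$ is a prime that is unramified in $K_C$. The ideals $\sigma(\p')$ are then pairwise coprime, so $\psi(F_\varphi)$ is not a unit.
\end{proof}

\section{Galois groups and inertia groups of Frobenius polynomials}\label{S:sieve}

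Fix a strongly compatible system and a component $C$ satisfying (\ref{E:star}). We use the notation of \S\ref{S:groups}. Let $\Omega\subseteq\Gal_K$ be the inverse image of $C$.

We enlarge $E$ so that it is Galois over $\QQ$, so that the tori of \S\ref{S:groups} are split, and so that the finitely many varieties, maps and automorphisms considered there are defined over $E$. Choose models for them over a ring $\OO_E[1/N]$. We take $N$ so divisible that Lemma~\ref{L:walls}(ii) and Lemma~\ref{L:cover} hold in every geometric fiber. We will enlarge $E$ and $N$ finitely many more times, independently of $\p$ and $y$, and shrink $\Lambda$ so that its primes split completely in $E$ and do not divide $N$. We still have $\sum_{\ell\in\Lambda}1/\ell=\infty$.

\begin{prop}\label{P:sieve}
Fix a number $y$. The following holds for almost all $\p$. Let $\varphi\in\Omega$ be a Frobenius element at $\p$, and let $t\in Z(\Qbar)$ have class $F_\varphi$.
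\begin{romanenum}
\item The group $\Gal_E$ acts transitively on the orbit $Wt$.
\item Let $Y'=\{\chi'=1\}$ be a wall of $Z'$, with $\chi'$ primitive. There are a prime $\ell>\max(y,7)$ with $\p\nmid\ell$, an embedding $\lambda\colon\Qbar\hookrightarrow\Qbar_\ell$ with $\lambda(E)\subseteq\QQ_\ell$, and points $a\in A(\ZZ_\ell)$ and $t'\in Z'(\Zbar_\ell)$ such that
\[
\lambda(t)=a\,\pi(t'),\qquad v(1-\chi'(t'))=\tfrac12,
\]
and such that the orbit of $t'$ under inertia is $\{t',w_{Y'}t'\}$.
\end{romanenum}
\end{prop}

\subsection{Lifting classes}

Some cosets of $\pi(H_\ell(\ZZ_\ell))$ are of no use for (ii). For example, $\PGL_2(\FF_\ell)-\operatorname{PSL}_2(\FF_\ell)$ contains no unipotent element. We begin by finding enough cosets on which classes lift to $Z'/W'$.

Let $m$ be the degree of the isogeny $A\times G'\to G^\circ$. If $K$ is a function field, then $m=1$ by Definition~\ref{D:strong}(c). We may assume that $\Sigma$ contains the archimedean places, and that the primes in $\Lambda$ do not divide $m$ or lie under $\Sigma$. For $\ell\in\Lambda$, consider the homomorphism
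\[
\kappa_\ell\colon\Gal_{K_0}\xrightarrow{\rho_\lambda}G_\ell^\circ(\QQ_\ell)\to G_\ell^\circ(\QQ_\ell)\big/A(\QQ_\ell)\,\pi(H_\ell(\QQ_\ell)).
\]
Its target embeds in the first Galois cohomology group of the kernel of the isogeny. So the target is abelian, is killed by $m$, and has order at most $m^2$. By Proposition~\ref{P:large} and the compactness of $\Gamma_\ell$, we have
\begin{equation}\label{E:kernel}
\rho_\lambda(\ker\kappa_\ell)\subseteq A(\ZZ_\ell)\,\pi(H_\ell(\ZZ_\ell)).
\end{equation}

Let $K_1$ be the maximal abelian extension of $K_0$ of exponent dividing $m$ that is unramified outside $\Sigma$. It is finite over $K_0$, and $\Delta\subseteq\Gal_{K_1}$. In the maximal abelian quotient of $\Gal_{K_0}$ killed by $m$, the image of $\Gal_{K_1}$ is topologically generated by the inertia groups outside $\Sigma$. Each of these is killed by all but at most one $\kappa_\ell$. Therefore
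\begin{equation}\label{E:independent}
\text{the $\kappa_\ell$ are independent random variables on $\Gal_{K_1}$.}
\end{equation}

Write $\Omega$ as a finite union of cosets $\varphi_i\Gal_{K_1}$. Each coset has Zariski dense image in $C$, and Frobenius elements are dense in $\Gal_K$. So we may take each $\varphi_i$ to be a Frobenius element whose class is represented by a point $t_i\in Z(\Qbar)$ with $D(t_i)\neq0$ and with trivial stabilizer in $W$.

Write $t_i=a_i\pi(t_i')$ with $a_i\in A$ and $t_i'\in Z'$. Enlarge $E$ and $N$ so that these points are defined over $\OO_E[1/N]$, and so that $N$ is divisible by the residue characteristics of the $\varphi_i$.

\begin{lemma}\label{L:lift}
For each $i$ and each $\ell\in\Lambda$, there is a morphism $f_{i,\ell}\colon H_\ell\to Z'/W'$ over $\ZZ_\ell$ with the following properties.
\begin{alphenum}
\item For $h\in H_\ell(\ZZ_\ell)$, the class of $\rho_\lambda(\varphi_i)\pi(h)$ is the image of $(a_i,f_{i,\ell}(h))$ in $Z/W$.
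\item Over $\Zbar_\ell$, there is an isomorphism of schemes $H_\ell\cong C'$ that identifies $f_{i,\ell}$ with $q$.
\end{alphenum}
\end{lemma}
\begin{proof}
Over $\Zbar_\ell$, both $H_\ell$ and our model of $G'$ are split semisimple models of $G'_{\Qbar_\ell}$. Every automorphism of $G'_{\Qbar_\ell}$ is the product of an inner automorphism and a pinned one. After conjugating $\rho_\lambda$, which does not change classes, we may thus assume that the two models agree.

Since $D(t_i)\neq0$, the element $\rho_\lambda(\varphi_i)$ is semisimple and conjugate to $t_i$. So it equals $a_i\pi(g)$ for some $g\in C'(\Qbar_\ell)$ conjugate to $t_i'$. Both $g$ and $s$ preserve the model of $G'$. Hence $s^{-1}g$ has integral image in the adjoint group, and so is itself integral. Define $f(h):=q(gh)$. This is a morphism over $\Zbar_\ell$ satisfying (a) and (b). It remains to show that it is defined over $\QQ_\ell$, for it is then defined over $\ZZ_\ell$.

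Let $\varpi\colon Z'/W'\to Z/W$ be induced by $z\mapsto a_i\pi(z)$. By (a) and Proposition~\ref{P:large}(iii), $\varpi\circ f$ takes the Zariski dense set $H_\ell(\ZZ_\ell)$ to $\QQ_\ell$-points. So $\varpi\circ f$ is defined over $\QQ_\ell$.

The point $f(1)=q(t_i')$ is $\QQ_\ell$-rational. The map $\varpi$ is unramified there, since $Z'\to Z$ is unramified and the two quotient maps are \'etale at $t_i'$ and $t_i$. Any Galois conjugate of $f$ agrees with $f$ at $1$ and has the same composition with $\varpi$. It therefore agrees with $f$ near $1$, and hence everywhere.
\end{proof}

\subsection{Local conditions}

For $\ell\in\Lambda$, we define compact open subsets of $(Z'/W')(\ZZ_\ell)$ of two kinds.
\begin{itemize}
\item Let $c$ be a conjugacy class of $W'$. Let $Z'_0\subseteq Z'$ be the dense open set of $z$ for which $D(z)\neq0$ and $\pi(z)$ has trivial stabilizer in $W$. Let $\calB_\ell(c)$ be the set of points whose reduction lies in $Z'_0/W'$ and has Frobenius class $c$ in the covering $Z'_0\to Z'_0/W'$.
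\item Let $\w$ be a $W'$-orbit of walls. Let $\calB_\ell(\w)$ be the set of points at which $v(D_\w)=1$ and whose reduction is not the image of a point lying on two walls.
\end{itemize}

\begin{lemma}\label{L:count}
There is a constant $\delta>0$ such that, for all large $\ell\in\Lambda$, all $i$, and each of these sets $\calB_\ell$, the proportion of $h\in H_\ell(\ZZ_\ell)$ with $f_{i,\ell}(h)\in\calB_\ell$ is at least $\delta/\ell$.
\end{lemma}
\begin{proof}
Let $\mathcal Y$ be a separated scheme of finite type over $\OO_E[1/N]$ whose generic fiber is geometrically irreducible of dimension $e$. Consider an $\FF_\ell$-variety that becomes isomorphic over $\overline\FF_\ell$ to a fiber of $\mathcal Y$. It has $\ell^e(1+O(\ell^{-1/2}))$ rational points, with a constant depending only on $\mathcal Y$. This follows from the trace formula and \cite{Del}, since the Betti numbers of the fibers are bounded. By Lemma~\ref{L:lift}(b), this estimate applies to the varieties below. Set $d:=\dim G'$.

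Take $w\in c$. Pull back the covering $Z_0'\to Z_0'/W'$ by $f_{i,\ell}$ modulo $\ell$, and twist it by $w$. By Lemma~\ref{L:cover}(iv), the twist has $(1+o(1))\ell^d$ rational points. They lie over points with Frobenius class $c$, and at most $|W'|$ lie over each. The proportion for $\calB_\ell(c)$ is thus at least $1/(2|W'|)$ for large $\ell$.

Now consider the hypersurface $D_\w\circ f_{i,\ell}=0$ modulo $\ell$. Remove its singular locus and the inverse image of the points that come from two walls. The latter is a proper closed subset of the hypersurface because $q$ is surjective. By Lemma~\ref{L:cover}(iii), what remains has $(1+o(1))\ell^{d-1}$ rational points. The differential of $D_\w\circ f_{i,\ell}$ is nonzero at each of them. So a proportion $1-1/\ell$ of their lifts satisfy $v(D_\w\circ f_{i,\ell})=1$. The proportion for $\calB_\ell(\w)$ is thus at least $1/(2\ell)$ for large $\ell$.
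\end{proof}

\subsection{Proof of Proposition~\ref{P:sieve}}

Fix one of the finitely many $c$ or $\w$, and write $\calB_\ell$ for the corresponding sets. We first prove the following claim for almost all $\p$:
\begin{equation}\label{E:claim}
\begin{gathered}
\text{there is a prime $\ell\in\Lambda$, with $\ell>y$ and $\p\nmid\ell$, such that}\\
\text{$\lambda(F_\varphi)$ lies in the image of $A(\ZZ_\ell)\times\calB_\ell$.}
\end{gathered}
\end{equation}

Fix $i$. Let $\calE_\ell$ be the set of $\gamma\in\varphi_i\Gal_{K_1}$ for which we can write
\[
\rho_\lambda(\varphi_i^{-1}\gamma)=a\,\pi(h),\qquad a\in A(\ZZ_\ell),\quad h\in H_\ell(\ZZ_\ell),\quad f_{i,\ell}(h)\in\calB_\ell .
\]
This set is open and closed. By Lemma~\ref{L:lift}(a), the class of $\rho_\lambda(\gamma)$ lies in the image of $A(\ZZ_\ell)\times\calB_\ell$ for each $\gamma\in\calE_\ell$.

Let $L$ be a finite set of large primes $\ell>y$ in $\Lambda$. On a coset $\gamma\Delta$, the events $\calE_\ell$ with $\ell\in L$ are independent by Proposition~\ref{P:large}(iii). If $\kappa_\ell(\varphi_i^{-1}\gamma)=1$, then $\calE_\ell$ has probability at least $\delta/\ell$ on this coset, by (\ref{E:kernel}) and Lemma~\ref{L:count}. Now average over $\gamma$ and use (\ref{E:independent}). The proportion of $\varphi_i\Gal_{K_1}$ lying in no $\calE_\ell$ is at most
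\begin{equation}\label{E:product}
\prod_{\ell\in L}\Big(1-\frac{\delta}{m^2\ell}\Big).
\end{equation}
This can be made arbitrarily small by enlarging $L$.

Conjugating $\varphi$ by $\Gal_{K_0}$ does not change $F_\varphi$. So, apart from finitely many primes, if (\ref{E:claim}) fails then a proportion at least $1/[K_0:K]$ of the Frobenius class at $\p$ lies in the sets just bounded. By the Chebotarev density theorem, these $\p$ have upper density at most a constant times (\ref{E:product}).

If $K$ is a function field, then $m=1$, so the bound holds on every coset of $\Delta$. Since $\Delta$ acts trivially on constants, Chebotarev's theorem applies degree by degree, and the conclusion again holds for natural density. This proves (\ref{E:claim}).

Take $\p$ satisfying (\ref{E:claim}) for every $c$ and every $\w$. Since $W'\to W$ is surjective, in each case we can write $\lambda(t)=a\pi(t')$, with $a\in A(\ZZ_\ell)$ and with $t'\in Z'(\Zbar_\ell)$ lying over $\calB_\ell$.

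From any of the sets $\calB_\ell(c)$, we see that $t$ has trivial stabilizer in $W$. Since $F_\varphi$ is defined over $E$, for $\tau\in\Gal_E$ we have $\tau(t)=w_\tau t$ with a unique $w_\tau\in W$. The $w_\tau$ form a subgroup of $W$. A Frobenius element at the prime supplied by $\calB_\ell(c)$ shows that this subgroup meets the image of $c$. So it meets every conjugacy class of $W$, and equals $W$ by Jordan's lemma. This proves (i).

Let $\w$ be the orbit of $Y'$, and take $\ell$ and $t'$ as supplied by $\calB_\ell(\w)$. The reduction of $t'$ lies on exactly one wall, which belongs to $\w$. By (i), composing $\lambda$ with an element of $\Gal_E$ allows us to replace $t'$ by any of its $W'$-translates. So we may assume that the wall is $Y'$. Then $D_\w(t')$ is a unit times $(1-\chi'(t'))^2$, which gives $v(1-\chi'(t'))=1/2$.

In particular, inertia moves $t'$. It preserves the orbit $W't'$ and fixes the reduction of $t'$, whose stabilizer is $\{1,w_{Y'}\}$. This proves (ii). \qed

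\section{Finding the walls}\label{S:finding}

Keep the notation of \S\ref{S:sieve}. Let $V$ be a representation as in \S\ref{SS:weights}, and assume that $E$ was chosen so that $V$ and its weights are defined over $E$. Let $P_\p$ be the characteristic polynomial of $F_\varphi$ on $V$. For $f\in X^+(Z_V)$ and $t\in Z$, we write $f(t)$ for the value of $f$ at the image of $t$.

\begin{thm}\label{T:general}
There is a number $y_0$ such that, for each $y\geq y_0$, the following holds for almost all $\p$. Let $\varphi\in\Omega$ be a Frobenius element at $\p$, and let $t\in Z(\Qbar)$ have class $F_\varphi$.
\begin{romanenum}
\item Evaluation at $t$ is an isomorphism $X^+(Z_V)\to\Phi_\p^+$ that takes the weights to the eigenvalues.
\item It takes $\calR(Z_V)$ onto $\calR_{\p,y}$.
\item Suppose that $\lambda$ has type $\chi(t)$, with $\ell>y$ and $\p\nmid\ell$. Each $\tau\in I_\lambda$ acts on the eigenvalues through an element of $W$ that fixes the wall $\{\chi=1\}$ pointwise.
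\end{romanenum}
\end{thm}

We take $\p$ as in Proposition~\ref{P:sieve} and Lemma~\ref{L:characters}. The number $y_0$ is chosen in \S\ref{SS:upper}.

\subsection{The character group}\label{SS:character}

Let $Y=\{\chi=1\}$ be a wall of $Z_V$, with $\chi$ primitive. It is the image of $A\times Y'$ for a wall $Y'=\{\chi'=1\}$ of $Z'$. The pullback of $\chi$ to $A\times Z'$ is nonconstant and equals $1$ on $A\times Y'$. So it is $(\chi')^k$ for some $k\neq0$.

Take $\lambda$ and $t'$ as in Proposition~\ref{P:sieve}(ii). No root of unity $\zeta$ satisfies $v(1-\zeta)=1/2$ when $\ell>3$. Hence
\begin{equation}\label{E:nontorsion}
\chi(t)\equiv1\pmod\lambda\qquad\text{and}\qquad\chi(t)\notin\mu_\infty .
\end{equation}
The element $w_{Y'}$ acts nontrivially on $Z_V$ and fixes $Y$ pointwise. Therefore
\begin{equation}\label{E:reflection}
(f\circ w_{Y'})/f\in\chi^\ZZ\qquad\text{for all }f\in X^+(Z_V).
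\end{equation}

We now prove (i). Evaluation takes the weights to the eigenvalues and is the identity on $\mu_\infty$, so it is surjective. Suppose that $f(t)\in\mu_\infty$. We must show that $f$ is constant.

By Proposition~\ref{P:sieve}(i), we have $f(wt)\in\mu_\infty$ for all $w\in W$. From (\ref{E:nontorsion}) and (\ref{E:reflection}), we deduce that $f\circ w_{Y'}=f$ for every wall $Y'$. The characters that define the walls of $Z'$ span $X^*(S')\otimes\QQ$, since the restrictions of the roots of $G'$ do. The linear parts of the $w_{Y'}$ are the reflections in these characters, for any $W'$-invariant inner product. So they have no common nonzero fixed vector, and $f$ is constant on $Z'$.

The group $G_C/G^\der$ is diagonalizable, and $S/\pi(S')$ maps to its identity component by an isogeny. Hence a power of $f$ is the restriction of a character $\psi$ of $G_C$. We have $\psi(F_\varphi)\in\mu_\infty$. By Lemma~\ref{L:characters}, $\psi$ is trivial on $G^\circ$, so $f$ is constant. This proves (i).

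\subsection{Every wall occurs}

Let $\chi\in\calR(Z_V)$, and take $Y'$ and $\lambda$ as in \S\ref{SS:character}. The number $\chi(t)$ is primitive in $\Phi_\p^+$ by (i), and it is congruent to $1$ modulo $\lambda$. The orbit of $t$ under $I_\lambda$ is $\{t,w_{Y'}t\}$. So by (\ref{E:reflection}), each ratio $\tau(b)/b$ of Definition~\ref{D:type} is a power of $\chi(t)$. Since $w_{Y'}$ moves some weight, (i) shows that these ratios are not all $1$. Thus $\lambda$ has type $\chi(t)$, and $\chi(t)\in\calR_{\p,y}$.

\subsection{Only walls occur}\label{SS:upper}

For each $w\in W'$, the fixed loci of $w$ on $Z'$ and on $Z_V$ are finite disjoint unions of translates of subtori. Enlarge $E$ and $N$ so that their components are defined over $E$, and so that in every fiber the fixed loci are the disjoint unions of the reductions of these components. Assume also that $N$ is divisible by the discriminant of $E$, and that $A\times C'\to C$ is finite \'etale over $\OO_E[1/N]$. These choices do not involve $\p$ or $y$, and we make them before applying Proposition~\ref{P:sieve}. Set $y_0:=N$.

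Take any embedding $\lambda\colon\Qbar\hookrightarrow\Qbar_\ell$ with $\ell>y_0$ and $\p\nmid\ell$. We claim that
\begin{equation}\label{E:unramified}
\lambda(t)=a\,\pi(t')\quad\text{with}\quad a\in A(\ZZ_\ell^\nr),\quad t'\in Z'(\Zbar_\ell),\quad q(t')\in(Z'/W')(\ZZ_\ell^\nr).
\end{equation}

Suppose that the first alternative of Definition~\ref{D:strong}(c) holds. Then $Z=A\times Z'$ and $Z/W=A\times Z'/W'$. The point $\lambda(t)$ is integral because $\rho_\lambda$ has compact image. Its class is unramified because it is defined over $E$. This gives (\ref{E:unramified}).

Suppose that the second alternative holds. Then $\rho_\lambda(\varphi)\in C(\ZZ_\ell^\nr)$ lifts to a $\ZZ_\ell^\nr$-point $(a,g)$ of $A\times C'$. Choose $t'\in Z'(\Zbar_\ell)$ with $q(t')=q(g)$. The points $a\pi(t')$ and $\lambda(t)$ have the same class. By Lemma~\ref{L:cover}(i), we can translate $t'$ by $W'$ to make them equal. This proves the claim.

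Now suppose that $\lambda$ has type $\chi(t)$, with $\chi\in X^+(Z_V)$ primitive, and set $Y:=\{\chi=1\}$. Take $\tau\in I_\lambda$, and extend it to an element of the inertia group of $\QQ_\ell$. By (\ref{E:unramified}), we have $\tau(t')=wt'$ for some $w\in W'$, and then $\tau(t)=wt$. By (i) and the definition of type, $(b\circ w)/b$ is a power of $\chi$ for every weight $b$. So $w$ fixes $Y$ pointwise. Part (iii) will follow once we know that $Y$ is a wall.

Choose $\tau$ so that it moves an eigenvalue. Then $w$ acts nontrivially on $Z_V$, its linear part there is a reflection, and $Y$ is a component of its fixed locus. By \S\ref{SS:weights}, the linear part of $w$ on $Z'$ is also a reflection. The components of the fixed locus of $w$ on $Z'$ are therefore hypersurfaces. By Lemma~\ref{L:cover}(ii), they are walls.

Inertia acts trivially on the residue field, so $w$ fixes the reduction of $t'$. This reduction thus lies on a wall $Y'$ that $w$ fixes pointwise. The image $Y_1$ of $A\times Y'$ is a wall of $Z_V$, and it is a component of the fixed locus of $w$. Both $Y$ and $Y_1$ contain the image of $t$ modulo $\lambda$. By our choice of $N$, we have $Y=Y_1$. So $\chi\in\calR(Z_V)$, which completes the proof of Theorem~\ref{T:general}. \qed

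\subsection{Proof of Theorem~\ref{T:ST}}

Take $G$ and $V$ as in Proposition~\ref{P:cases}. The image of $G$ in $\GL(V)$ is $G_\rho$. Each of the finitely many components of $G$ over the given component $C$ of $G_\rho$ satisfies (\ref{E:star}), and we apply Theorem~\ref{T:general} to it.

The points of the compact form of $Z_V$ are the homomorphisms $X^+(Z_V)\to U(1)$ that are the identity on $\mu_\infty$. Theorem~\ref{T:general} identifies this set with $\mathbb T_\p$. It identifies the characteristic polynomial on $V$ with $\prod_b(x-u(b))$, and the density of Lemma~\ref{L:walls}(iii) with (\ref{E:density}). That lemma, applied to $G_\rho$, gives $\nu_{\p,y}=\nu_C$. \qed

\subsection{Proof of Theorem~\ref{T:main}}

Apply Theorem~\ref{T:general} to the components of $G$ that map to $G_\rho^\circ$. For these, $Z_V$ is a maximal torus of $G_\rho^\circ$. Its character group is generated by the weights, so evaluation at $t$ identifies it with $\Phi_\p$. This proves (i).

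Write a root as $\alpha=\chi^k$, with $\chi$ a primitive character and $k\geq1$. We have $k\leq2$ because $\langle\alpha,\alpha^\vee\rangle=2$. The walls are the components of the kernels of the roots. So $\alpha$ contributes $\chi$ to $\calR(Z_V)$ if $k=1$, and contributes $\chi$ and $-\chi$ if $k=2$. Since the root system is reduced, this proves (ii).

The only nontrivial element of the Weyl group that fixes a component of $\ker\alpha$ pointwise is the reflection $s_\alpha$. So (iii) follows from Theorem~\ref{T:general}(iii). \qed

\begin{remark}
In case (N), the group $G_\rho^\circ$ and the classes $F_\varphi$ are defined over $\QQ$. Take $T$ to be defined over $\QQ$. For $\tau\in\Gal_\QQ$ and a character $\chi$, we have $\tau(\chi(t))=({}^\tau\chi)(w_\tau t)$ with $w_\tau\in W$. So the action of $\Gal_\QQ$ on $\Phi_\p$ gives the outer Galois action on the root datum. As in \cite{Zyw}, this determines $G_\rho^\circ$ over $\QQ$ up to an inner form.
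\end{remark}

\subsection{Proof of Corollary~\ref{C:universal}}

Only countably many families $(P_\p)_\p$ arise in cases (F) and (N). This is clear in case (N). In case (F) it follows from \cite{Laf}, since there are countably many cuspidal automorphic representations whose central character has finite order. Enumerate the families.

Choose $N_1<N_2<\cdots$ tending to infinity with the following property. For each of the first $k$ families and all $x\geq N_k$, at most a proportion $1/k$ of the primes of norm at most $x$ are exceptional for some integer $y$ with $y_0\leq y\leq k$. This is possible because a finite union of sets of density $0$ has density $0$.

Define $y(N):=k$ for $N_k\leq N<N_{k+1}$, and $y(N):=1$ for $N<N_1$. For a fixed family, only finitely many primes have $y(N(\p))<y_0$. If $N_k\leq x<N_{k+1}$ with $k$ large, the remaining exceptional primes make up at most a proportion $1/k$ of those of norm at most $x$. \qed

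\begin{thebibliography}{BHKT}

\bibitem[BHKT]{BHKT} G.~B\"ockle, M.~Harris, C.~Khare and J.~Thorne, \emph{$\hat G$-local systems on smooth projective curves are potentially automorphic}, Acta Math. \textbf{223} (2019), 1--111.

\bibitem[Cha]{Cha} F.~Charles, \emph{On the Picard number of K3 surfaces over number fields}, Algebra Number Theory \textbf{8} (2014), 1--17.

\bibitem[Chav]{Chav} N.~Chavdarov, \emph{The generic irreducibility of the numerator of the zeta function in a family of curves with large monodromy}, Duke Math. J. \textbf{87} (1997), 151--180.

\bibitem[Chin]{Chin} C.~Chin, \emph{Independence of $\ell$ of monodromy groups}, J. Amer. Math. Soc. \textbf{17} (2004), 723--747.

\bibitem[Del]{Del} P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem[Dri]{Dri} V.~Drinfeld, \emph{On the pro-semisimple completion of the fundamental group of a smooth variety over a finite field}, Adv. Math. \textbf{327} (2018), 708--788.

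\bibitem[Hen]{Hen} G.~Henniart, \emph{Repr\'esentations $\ell$-adiques ab\'eliennes}, S\'eminaire de Th\'eorie des Nombres, Paris 1980--81, Progr. Math. \textbf{22}, Birkh\"auser, 1982, 107--126.

\bibitem[JKZ]{JKZ} F.~Jouve, E.~Kowalski and D.~Zywina, \emph{Splitting fields of characteristic polynomials of random elements in arithmetic groups}, Israel J. Math. \textbf{193} (2013), 263--307.

\bibitem[Kat]{Kat} N.~Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud. \textbf{124}, Princeton University Press, 1990.

\bibitem[KZ]{KZ} M.~Kisin and R.~Zhou, \emph{Independence of $\ell$ for Frobenius conjugacy classes attached to abelian varieties}, arXiv:2103.09945.

\bibitem[Laf]{Laf} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. \textbf{147} (2002), 1--241.

\bibitem[Lar]{Lar} M.~Larsen, \emph{Maximality of Galois actions for compatible systems}, Duke Math. J. \textbf{80} (1995), 601--630.

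\bibitem[LP]{LP} M.~Larsen and R.~Pink, \emph{On $\ell$-independence of algebraic monodromy groups in compatible systems of representations}, Invent. Math. \textbf{107} (1992), 603--636.

\bibitem[LR]{LR} A.~Lubotzky and L.~Rosenzweig, \emph{The Galois group of random elements of linear groups}, Amer. J. Math. \textbf{136} (2014), 1347--1383.

\bibitem[Moh]{Moh} S.~Mohrdieck, \emph{Conjugacy classes of non-connected semisimple algebraic groups}, Transform. Groups \textbf{8} (2003), 377--395.

\bibitem[Ser]{Ser} J-P.~Serre, \emph{Lettres \`a Ken Ribet du 1/1/1981 et du 29/1/1981}, \OE uvres IV, no.~133, Springer, 2000.

\bibitem[Ste]{Ste} R.~Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. \textbf{80} (1968).

\bibitem[vL]{vL} R.~van Luijk, \emph{K3 surfaces with Picard number one and infinitely many rational points}, Algebra Number Theory \textbf{1} (2007), 1--15.

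\bibitem[Wen]{Wen} R.~Wendt, \emph{Weyl's character formula for non-connected Lie groups and orbital theory for twisted affine Lie algebras}, J. Funct. Anal. \textbf{180} (2001), 31--65.

\bibitem[Zyw]{Zyw} D.~Zywina, \emph{Determining monodromy groups of abelian varieties}, arXiv preprint, September 2020.

\end{thebibliography}

\end{document}
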